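# Posterior contraction implies frequentist coverage, for every prior and almost every truth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the frequentist coverage of nonparametric credible sets without assumptions on the form of the prior. Our basic result is a lower bound on the spread of an arbitrary posterior distribution: outside a negligible set of truths, a posterior is unlikely to be both accurate and overconfident. In the inverse signal-in-white-noise model it follows that, at almost every truth of a given regularity where the posterior contracts at the minimax rate, the ordinary credible ball around the posterior mean, blown up by a factor $L$, has asymptotic coverage at least $1-CL^{-c}$. For suitably high credible levels we obtain similar results in density estimation, classification and regression, both for balls and for pointwise intervals. The results for balls allow logarithmic losses in the rate, and so apply to deep Gaussian processes, neural networks and tree ensembles. An example shows that the power law in the lower bound cannot be improved.

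## 1. Introduction

A posterior distribution delivers both an estimate and a statement about the accuracy of that estimate. For the estimate there is a general frequentist theory. Since Ghosal, Ghosh and van der Vaart (2000), rates of contraction have been derived for most priors in use. A rate of contraction, however, bounds the spread of the posterior only from above. It leaves open that the posterior occupies a region much smaller than its distance to the truth, in which case credible sets are misleading.

That credible sets can fail was shown by Cox (1993) and Freedman (1999). Knapik, van der Vaart and van Zanten (2011) found good coverage for Gaussian priors that undersmooth the truth. For procedures that adapt to unknown regularity, some truths must be given up [Low (1997), Robins and van der Vaart (2006)]. Following Giné and Nickl (2010), Szabó, van der Vaart and van Zanten (2015) showed that few need be: for a particular empirical Bayes procedure in the white noise model, credible balls blown up by a constant cover all "polished tail" sequences.

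Later work has treated other priors and sets one family at a time; see, for instance, Sniekers and van der Vaart (2015), Belitser (2017), Ray (2017) and Castillo and Ročková (2021). The closest work to ours is Rousseau and Szabó (2020). They treat general models and sieve priors, with a blow-up factor of order $\sqrt{\log n}$. Their conditions include upper bounds on the prior mass of small balls, and they point to the lack of a general understanding of coverage. Kleijn (2021) allows general priors, but enlarges the credible set by neighbourhoods whose size has to be supplied by the user.

In this paper we show that, for typical truths, no condition on the prior is needed beyond contraction itself. If the posterior contracts at the minimax rate, then its own spread is of the order of its error. Here "typical" refers to a random series of the given regularity, which need not be related to the prior in any way. The exceptional truths form a null set for this series. In this respect overconfidence resembles superefficiency [Le Cam (1953), Barron and Hengartner (1998)].

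The reason is that an accurate posterior must move when the truth moves, while by Bayes' formula it can move only by reweighting the mass it already has. Several ingredients of this argument are classical. The derivative of the posterior mean is a posterior covariance [Hatsell and Nolte (1971)], and Watanabe (2010) uses a leave-one-out counterpart of this fact. Integration by parts over the truth underlies the van Trees inequality [Gill and Levit (1995)] and the tracing attacks of Dwork et al. (2015) and Cai, Wang and Zhang (2023). These ideas bound the *expected* posterior variance. That is not enough for coverage, because the expectation may come from rare samples or from rare truths. Our main work is to bound the lower tail of the spread, at all but exponentially few truths.

The conclusion is specific to Bayesian updating. A point mass at a minimax estimator also contracts optimally, but has no spread.

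Section 2 describes the models and Section 3 contains the results. Sections 4–7 give the proofs, which rely on three lemmas collected in Section 8. Section 9 discusses limitations.

### 1.1. Notation

We write $\|\cdot\|$ for the $\ell^2$-norm and $|\cdot|$ for the Euclidean norm or the norm of a generic Hilbert space. For a map $V$ into a Hilbert space, $\mu V=\int V\,d\mu$ and $\operatorname{var}_\mu V=\mu|V-\mu V|^2$. The uniform distribution on $U=[-1,1]^N$ is denoted by $\lambda$, and $w_j=1-u_j^2$ for $u\in U$. Positive constants $C,c$ may change from line to line, and $a\lesssim b$ means $a\le Cb$. **No constant depends on the prior.**

## 2. Statistical models and credible sets

### 2.1. The sequence model

We observe
$$X_i=\kappa_i\theta_{0,i}+n^{-1/2}Z_i,\qquad i=1,2,\dots,\tag{2.1}$$
where $\theta_0\in\ell^2$, the $Z_i$ are independent standard normal, and $\kappa_i\asymp i^{-p}$ are known positive numbers, with $p\ge0$. We put $d(\theta,\theta')=\|\theta-\theta'\|$ and $D=1+2p$.

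To define typical truths of regularity $\beta>0$, let $Q$ be the law of
$$\theta_i=\theta_i^*+i^{-1/2-\beta}\xi_i .\tag{2.2}$$
Here $\theta^*\in\ell^2$ is arbitrary, and the $\xi_i$ are i.i.d., with finite variance and a density that is bounded away from zero on some interval. Examples are the uniform distribution on a hyperrectangle, the Gaussian law $\bigotimes_i N(0,i^{-1-2\beta})$, and all their translates.

### 2.2. Sampling models

The parameter is now a function $\theta=f$ on $[0,1]^D$. We observe a sample of size $n$ from a density $q_f$, in one of three models.

- *Density estimation:* $q_f(z)=f(z)$.
- *Classification:* $z$ is uniform and $y\mid z\sim\text{Bernoulli}(f(z))$.
- *Regression:* $z$ is uniform and $y\mid z\sim N(f(z),1)$.

The metric is the Hellinger distance, $d(f,f')^2=\int(\sqrt{q_f}-\sqrt{q_{f'}})^2$. We let $Q$ be the law of
$$f=f^*+\sum_{l\ge0}2^{-l\beta}\sum_{k\in\{0,\dots,2^l-1\}^D}\xi_{lk}\,\varphi(2^l\cdot-k).\tag{2.3}$$
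The $\xi_{lk}$ are i.i.d. uniform on $[-1,1]$. The function $\varphi$ is bounded, has integral zero, vanishes outside $[0,1)^D$ and is nonzero almost everywhere inside. We assume that all functions (2.3) take values in a fixed compact subset of $(0,\infty)$, $(0,1)$ or $\mathbb R$, respectively, and that $\int f^*=1$ in the first model. If $\varphi$ is smooth, $f^*$ is $\beta$-Hölder and $\beta\notin\mathbb N$, then $Q$ is carried by a Hölder ball of order $\beta$.

In all four models we call sets $\Theta_n$ *typical* if $Q(\Theta_n^c)\le\exp(-n^c)$ for some $c>0$ and all large $n$. By the Borel–Cantelli lemma, $Q$-almost every truth then belongs to $\Theta_n$ eventually.

### 2.3. Contraction and credible balls

The priors $\Pi_n$ are arbitrary, apart from the usual requirements that the likelihood is jointly measurable and the posterior is well defined. The posterior *contracts at rate $\varepsilon_n$ on $\Theta_0$* if
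$$\sup_{\theta_0\in\Theta_0}E_{\theta_0}\Pi_n\big(d(\theta,\theta_0)>\varepsilon_n\mid X\big)\to0.\tag{2.4}$$
The set $\Theta_0$ may be a single point. We measure the loss relative to the minimax rate $n^{-\beta/(2\beta+D)}$ by
$$K_n=n\varepsilon_n^{2+D/\beta},\qquad\text{and assume that } 1\le K_n=n^{o(1)}.\tag{2.5}$$
Thus $K_n$ is constant if $\varepsilon_n$ is a multiple of the minimax rate.

Condition (2.4) does not control the posterior mean. When the mean is used as the center, we assume instead that, for every $\eta>0$,
$$\sup_{\theta_0\in\Theta_0}P_{\theta_0}\Big(\int_{\|\theta-\theta_0\|>\varepsilon_n}\|\theta-\theta_0\|\,d\Pi_n(\theta\mid X)>\eta\varepsilon_n\Big)\to0.\tag{2.6}$$
By the Cauchy–Schwarz inequality, this holds if the posterior mass in (2.4) is $o_P(\varepsilon_n^2)$ and the posterior second moment of $\|\theta-\theta_0\|$ is $O_P(1)$.

Let $\hat\theta_n$ be an estimator, and let $\hat r_n$ be the smallest radius for which the ball around $\hat\theta_n$ has posterior mass at least $1-\gamma$. We study the sets
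$$\hat C_n(\gamma,L)=\{\theta: d(\theta,\hat\theta_n)\le L\hat r_n\}.$$

## 3. Main results: Coverage for arbitrary priors

A result for all priors must allow exceptional truths that depend on the prior. Take any $\theta_0$ in (2.1), polished tail or not, and a prior $\Pi$ without an atom at $\theta_0$. Put $\Pi_n=(\Pi+\delta_{\theta_n})/2$ with $\theta_n=\theta_0+(1/n,0,\dots)$. The likelihood ratio of $\theta_n$ to $\theta_0$ tends to one. The $\Pi$-integrated likelihood ratio tends to zero, because $\theta_0$ can be tested consistently against the complement of a cylinder set of arbitrarily small $\Pi$-mass. With probability tending to one the smallest credible ball is therefore $\{\theta_n\}$, which misses $\theta_0$ however much it is blown up.

The following theorems show that no prior has many such truths. In the first two, $C$ and $c$ depend only on $Q$ and the model.

**Theorem 3.1.** *In the sequence model let $\varepsilon_n=Mn^{-\beta/(2\beta+D)}$ with $M\ge1$, put $K=M^{2+D/\beta}$, and let $\hat\theta_n$ be the posterior mean. For any priors $\Pi_n$ and any $L\ge1$ there are typical sets $\Theta_n$ such that (2.6) implies, for every $0<\gamma\le1/2$,*
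$$\liminf_{n\to\infty}\ \inf_{\theta_0\in\Theta_0\cap\Theta_n}P_{\theta_0}\big(\theta_0\in\hat C_n(\gamma,L)\big)\ \ge\ 1-CL^{-c/K}.$$
*In particular, for $Q$-almost every $\theta_0$ at which (2.6) holds for some $M$, the coverage of $\hat C_n(\gamma,L_n)$ tends to one whenever $L_n\to\infty$.*

Neither $Q$ nor $\beta$ enters the credible set. For a prior that is rate-adaptive in the sense of (2.6), the theorem applies at every regularity in the range of adaptation, and $\hat r_n=O_P(\varepsilon_n)$. The blown-up 95% credible ball is then an adaptive confidence set that is honest over typical truths.

The next theorem allows any center, any of the four models, and a loss in the rate. The credible level now governs the coverage.

**Theorem 3.2.** *In any of the four models, assume (2.5), and let $0<\gamma_n\le1/2$ and $L_n\ge C\sqrt{K_n}$. For any priors $\Pi_n$ there are typical sets $\Theta_n$ such that (2.4) implies, for every choice of center,*
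$$\inf_{\theta_0\in\Theta_0\cap\Theta_n}P_{\theta_0}\big(\theta_0\in\hat C_n(\gamma_n,L_n)\big)\ \ge\ 1-C\gamma_n^{\,c/K_n}-o(1).$$
*The same holds if $d$ is replaced, in both (2.4) and $\hat C_n$, by a larger metric, such as the $L^2$-distance in regression.*

At the minimax rate, any confidence level is therefore attained with a fixed credible level and a fixed blow-up factor.

In applications one usually plots pointwise intervals. Wahba (1983) and Nychka (1988) judged these by the fraction of points at which they cover the true function, and Sniekers and van der Vaart (2015) studied this fraction for scaled Gaussian priors. This form of coverage also follows from contraction.

**Theorem 3.3.** *In any of the sampling models let $\varepsilon_n=Mn^{-\beta/(2\beta+D)}$ and $\alpha>0$. There are $\gamma>0$ and $L<\infty$, depending only on $\alpha$, $M$, $Q$ and the model, with the following property. Let the priors be arbitrary, let $I_n(z)$ be $(1-\gamma)$-credible intervals for $f(z)$, and let $I_n(z,L)$ be these intervals blown up by $L$ about their midpoints. There are typical sets $\Theta_n$ such that (2.4) implies*
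$$\liminf_{n\to\infty}\ \inf_{f_0\in\Theta_0\cap\Theta_n}\int_{[0,1]^D}P_{f_0}\big(f_0(z)\in I_n(z,L)\big)\,dz\ \ge\ 1-\alpha .$$

By Chebyshev's inequality, this applies to the posterior mean plus or minus a fixed multiple of the posterior standard deviation.

Theorems 3.1 and 3.2 are proved in Section 5, and Theorem 3.3 in Section 6.

### 3.1. A lower bound on posterior spread

The results on balls derive from a finite-sample inequality for small perturbations of an arbitrary parameter. It holds in the sequence model and in any i.i.d. model with densities $q_\theta$ on a Euclidean sample space, equipped with the Hellinger distance.

A family $\{\theta(u):u\in U\}$ is called a *cube of size $\rho$, with constants $A,K\ge1$,* in the following cases.

- *Sequence model.* For a set $J$ of $N$ indices, and with $e_j$ the unit vectors,
$$\theta(u)=\theta(0)+\frac{\rho}{\sqrt N}\sum_{j\in J}u_je_j,\qquad K_j:=\frac{n\kappa_j^2\rho^2}{N}\in[A^{-2},K].$$
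- *I.i.d. model.* We have $\rho\le1$ and $n\rho^2/N\le K$. The densities $q_u=q_{\theta(u)}$ are positive and continuously differentiable in $u$. At each $(u,x)$ at most one of the scores $s_j=\partial\log q_u/\partial u_j$ is nonzero, and
$$\int |s_j|^kq_u\le\frac{(A\rho)^k}{N}\quad(k=2,4),\qquad d\big(\theta(u),\theta(v)\big)\ge\frac{\rho|u-v|}{\sqrt N}.$$

Write $P_u=P_{\theta(u)}$. Let $r^*(\gamma)$ be the infimum of the radii of all balls of posterior mass at least $1-\gamma$, with centers anywhere in the ambient Hilbert space. Accuracy is expressed by the events
$$\mathcal A_u=\Big\{\Pi\big(d(\theta,\theta(u))\le\tfrac{\rho}{100}\mid X\big)\ge0.99\Big\},$$
$$\mathcal B_u=\Big\{\int_{\|\theta-\theta(u)\|>\rho/100}\|\theta-\theta(u)\|\,d\Pi(\theta\mid X)\le\eta\rho\Big\}.$$
Put $\zeta=(K/N)^{1/8}$ in the sequence model and $\zeta=(K/N)^{1/8}+K\sqrt\rho$ in the i.i.d. model.

**Theorem 3.4.** *There are $C,c$, depending only on $A$, such that for every cube, every prior $\Pi$ and every $\gamma\in(0,1)$,*
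$$P_u\big(r^*(\gamma)<c\rho/\sqrt K\big)\le C\big(\gamma^{c/K}+P_u(\mathcal A_u^c)+\zeta\big)\tag{3.1}$$
*for all $u$ outside a set of $\lambda$-measure at most $C\exp(-c(N/K)^{1/4})$. In the sequence model, for every $0<\eta\le10^{-4}$, the posterior mean $\hat\theta$ satisfies*
$$P_u\Big(\Pi\big(\|\theta-\hat\theta\|\le\eta\rho\mid X\big)\ge\tfrac12\Big)\le C\big(\eta^{c/K}+P_u(\mathcal B_u^c)+\zeta\big)\tag{3.2}$$
*outside a set obeying the same bound.*

The proof is given in Section 4. When $K=n\rho^2/N$, the threshold in (3.1) is $c\sqrt{N/n}$. A posterior that has learned $N$ coordinates must thus display the uncertainty that goes with estimating $N$ coordinates.

### 3.2. Sharpness

For Gaussian priors a constant blow-up factor can give coverage tending to one. The bounds of Theorem 3.4 do not tend to zero for fixed $\gamma$ and $\eta$, and this cannot be repaired.

**Proposition 3.5.** *There are universal constants $K_0,C,c$ with the following property. Fix $K\ge K_0$ and $\delta\in(0,1)$, and consider cubes in the sequence model with $\kappa_i=1$, $n\rho^2/N=K$ and $N\to\infty$. There are priors, supported within distance $2\rho$ of $\theta(0)$, such that for $u\sim\lambda$ and $X\sim P_u$:*

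1. *$\Pi(\|\theta-\theta(u)\|>\rho/100\mid X)\to0$ in probability;*
2. *with probability at least $c\delta^{C/K}-o(1)$, the posterior gives mass at least $1-\delta$ to a single point at distance at least $\rho/1600$ from $\theta(u)$.*

The proof is given in Section 7. The choices $\delta=\gamma$ and $\delta=\eta/4$ show that the exponents in (3.1) and (3.2) are of the right order $1/K$.

### 3.3. Examples

The theorems convert any contraction result for a class that carries $Q$ into a coverage result.

Contraction at the exact minimax rate over Hölder classes is known for Gaussian process priors of matching regularity in density estimation and classification [van der Vaart and van Zanten (2008)], and for adaptive log-spline priors [Ghosal, Lember and van der Vaart (2008)]. For these priors, Theorems 3.2 and 3.3 give coverage with a constant blow-up factor.

Rates that are minimax up to a logarithmic factor are known for deep Gaussian processes [Finocchio and Schmidt-Hieber (2023)], Bayesian neural networks [Kong and Kim (2024)] and, for $\beta\le1$, Bayesian additive regression trees [Jeong and Ročková (2023)]. Suppose that $K_n\le(\log n)^t$ for some $t>0$. Then Theorem 3.2 gives coverage tending to one, at $Q$-almost every truth, for
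$$L_n=(\log n)^{t},\qquad \gamma_n=\exp\big(-(\log n)^{t+1}\big).$$
The radius remains within a logarithmic factor of the minimax rate if the center has error $O_P(\varepsilon_n)$ and the posterior mass in (2.4) is at most $\gamma_n$. The usual testing arguments give the much smaller bound $e^{-cn\varepsilon_n^2}$ for this mass. We know of no earlier coverage results for the whole function under these three posteriors.

For rates $(n/\log n)^{-\beta/(2\beta+D)}$ the factor $\sqrt{K_n}$ equals $\sqrt{\log n}$, the factor found by Rousseau and Szabó (2020) for sieve priors.

## 4. Proof of Theorem 3.4

We need a measure of spread that changes by a small *relative* amount when the posterior is updated. Let $\mu$ be a probability measure on the parameter set, $V$ a measurable map into a separable Hilbert space, and $r>0$. Define the *dispersion*
$$T(\mu)=\max E\,k(V_1,V_2),\qquad k(v,v')=\big(|v-v'|/r-1\big)_+\wedge1,$$
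where the maximum is over all pairs $(V_1,V_2)$ whose two marginals equal the law of $V$ under $\mu$. Its properties are given in Lemma 8.1.

For $\delta,t_1>0$ and $0<\omega\le1$, put
$$G(t)=(1+t/\delta)^{-\omega},\qquad g(t)=\big(G(t)-G(t_1)\big)_+ .$$
Then $g$ vanishes on $[t_1,\infty]$, and
$$g\le G\le g+(\delta/t_1)^\omega,\qquad |g(t)-g(t')|\le|G(t)-G(t')|,\qquad t|G'(t)|\le\omega G(t).\tag{4.1}$$

### 4.1. Reduction to a bound on the scores

In the sequence model let $B$ be the ball of radius $2\rho$ around $\theta(0)$, and put
$$V(\theta)=(\theta_j)_{j\in J},\qquad \psi(\theta)=\sqrt N\big(V(\theta)-V(\theta(0))\big)/\rho .$$

In the i.i.d. model the bound on the scores gives $d(\theta(u),\theta(v))\le A\rho|u-v|/(2\sqrt N)$. Let $B$ be the ball of radius $2A\rho$ around $\theta(0)$, and put $V(\theta)=\sqrt{q_\theta}$. By Kirszbraun's theorem the map $\sqrt{q_u}\mapsto u$ extends to $L^2$ with the same Lipschitz constant $\sqrt N/\rho$. Let $\psi(\theta)$ be this extension evaluated at $V(\theta)$ and projected onto $U$.

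In both cases $B$ contains the ball of radius $\rho$ around every $\theta(u)$, and
$$\psi(\theta(u))=u,\qquad |\psi(\theta)-\psi(\theta')|\le\frac{\sqrt N}{\rho}|V(\theta)-V(\theta')|\le\frac{\sqrt N}{\rho}d(\theta,\theta').$$
Moreover, $|\psi|\le2\sqrt N$ on $B$.

Let $\mu$ be the posterior conditioned on $B$, and put $T=T(\mu)$ and $\hat\psi=\mu\psi$. If $\mu$ is undefined, set $T=\infty$ and $\hat\psi=0$. These statistics do not depend on $u$. For a small constant $c_0\le1$ depending on $A$, choose
$$r^2=c_0\rho^2/K,\qquad t_1=\omega=c_0/K .$$
Lemma 8.1(b) gives
$$\operatorname{var}_\mu V\le10A^2c_0\rho^2/K\qquad\text{whenever }g(T)>0.\tag{4.2}$$

Let $S_j$ be the score of the full data for $u_j$, and let $H=g(T)(u-\hat\psi)$. We show in Sections 4.2 and 4.3 that, for every $\delta>0$ and almost every $u$,
$$\sum_jw_jE_u[H_jS_j]\ \ge\ -N\big(\tfrac14E_uG(T)+C\zeta\big).\tag{4.3}$$

Assume this for now. For a bounded statistic $Y$, the map $u\mapsto E_uY$ is Lipschitz with constant $A\sqrt K\sup|Y|$, and its partial derivatives are $E_u[YS_j]$ almost everywhere. Hence $R(u)=E_uH$ is Lipschitz, $|R|\le3\sqrt N$, and
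$$\partial_j(w_jR_j)=w_jE_ug(T)+w_jE_u[H_jS_j]-2u_jR_j .$$
Writing $\bar w=N^{-1}\sum_jw_j$, we obtain $\sum_j\partial_j(w_jR_j)\ge NF$ for
$$F(u)=E_u\Big[g(T)\Big(\bar w-\frac{2|u-\hat\psi|}{\sqrt N}\Big)-\frac14G(T)\Big]-C\zeta .$$

The function $F$ is Lipschitz with constant $C\sqrt K$. By Lemma 8.3 with $\sigma=(K/N)^{1/8}$, we have $F\le2\zeta$ outside a set of measure $\exp(1-c(N/K)^{1/4})$. By Hoeffding's inequality, $\bar w\ge1/2$ outside a set of measure $e^{-N/18}$. Fix $u$ outside these two sets.

We always have $|u-\hat\psi|\le3\sqrt N$. On $\mathcal A_u$ we have $|u-\hat\psi|\le(0.01+0.03)\sqrt N$. The factor multiplying $g(T)$ in $F$ is therefore at least $3/8-6\cdot1_{\mathcal A_u^c}$. By (4.1),
$$F(u)\ge\tfrac18E_uG(T)-\tfrac38(\delta/t_1)^\omega-6P_u(\mathcal A_u^c)-C\zeta .$$
Since $t_1^{-\omega}=\omega^{-\omega}\le2$ and $G(\delta)\ge1/2$, it follows that
$$P_u(T\le\delta)\le C\big(\delta^{c_0/K}+P_u(\mathcal A_u^c)+\zeta\big).\tag{4.4}$$

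Suppose that $\mathcal A_u$ holds and $r^*(\gamma)<r/2$. Then some set of diameter at most $r$ has $\mu$-mass at least $1-\gamma/0.99$, so $T\le3\gamma$ by Lemma 8.1(a). Thus (4.4) with $\delta=3\gamma$ proves (3.1).

### 4.2. Proof of (4.3) in the sequence model

We may assume that $\Pi(B)>0$, since otherwise $P_u(\mathcal A_u^c)=1$ and the theorem is trivial. The variables
$$y_j=\sqrt N\big(X_j/\kappa_j-\theta_j(0)\big)/\rho,\qquad j\in J,$$
are independent $N(u_j,1/K_j)$, and $S_j=K_j(y_j-u_j)$. Condition on the other observations. Then $\mu=\mu_y$ is proportional to $\exp(\sum_jK_jy_j\psi_j)$ times a fixed finite measure on $B$. Consequently,
$$\partial\hat\psi_i/\partial y_j=K_j\operatorname{cov}_\mu(\psi_i,\psi_j).\tag{4.5}$$

Because $\psi$ is bounded on $B$, both $\hat\psi$ and $T$ are Lipschitz in $y$. Gaussian integration by parts shows that the left side of (4.3) equals
$$E_u\Big[\langle v,\nabla_y\,g(T)\rangle-g(T)\sum_jw_jK_j\operatorname{var}_\mu\psi_j\Big],\qquad v_j=w_j(u_j-\hat\psi_j).$$
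By (4.2), the subtracted term is at most $10A^2c_0N\,G(T)$.

The density of $\mu_{y+tv}$ relative to $\mu_y$ is $1+t\sum_jK_jv_j(\psi_j-\hat\psi_j)+O(t^2)$, uniformly on $B$. The sum is at most $K\cdot3\sqrt N\cdot4\sqrt N$ in absolute value. Lemma 8.1(c) and (4.1) give, at every point of differentiability,
$$|\langle v,\nabla_y\,g(T)\rangle|\le36KN\,T|G'(T)|\le36c_0N\,G(T).$$
Hence (4.3) holds if $(10A^2+36)c_0\le1/4$.

### 4.3. Proof of (4.3) in the i.i.d. model

Let $\mu'$ be the conditioned posterior based on the first $n-1$ observations, and $\mu'_x$ its update by a further observation $x$. Regard $H_j$ as a function of the measure. The posterior is symmetric in the observations and $\int s_jq_u=0$, so
$$E_u[H_jS_j]=nE_u\int\big(H_j(\mu'_x)-H_j(\mu')\big)s_j(x)q_u(x)\,dx .\tag{4.6}$$
If $\mu'$ is undefined, then so is $\mu_x'$, and the integrand vanishes. Otherwise apply Lemma 8.2 to $\mu'$, with $q=q_u$ and $\chi=\psi_j$.

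Every element of $B$ is within distance $3A\rho$ of $\theta(u)$. The functions $a$ and $b$ of the lemma therefore satisfy
$$\int a^2q_u\le18A^2\rho^2,\qquad\int b^2q_u=\operatorname{var}_{\mu'}V .$$
Put $s=\sum_j|s_j|$. The scores have disjoint supports, so $\int s^kq_u\le(A\rho)^k$ for $k=2,4$. The Cauchy–Schwarz and Hölder inequalities give
$$\int as\,q_u\lesssim\rho^2,\qquad \int(a^2\wedge1)s\,q_u\le\Big(\int a^2q_u\Big)^{3/4}A\rho\lesssim\rho^{5/2},$$
and
$$\int b\sum_j\operatorname{sd}_{\mu'}(\psi_j)|s_j|\,q_u\le(\operatorname{var}_{\mu'}V)^{1/2}\Big(\frac{A^2\rho^2}{N}\operatorname{var}_{\mu'}\psi\Big)^{1/2}\le A\operatorname{var}_{\mu'}V .$$

Insert these bounds in (4.6), and use (4.2) for $\mu'$ and $n\rho^2\le KN$. This yields
$$\sum_j\big|E_u[H_jS_j]\big|\le CN\big(c_0E_uG(T(\mu'))+K\sqrt\rho\big),$$
with $C$ independent of $c_0$. The second assertion of Lemma 8.2 gives $E_uG(T(\mu'))\le2E_uG(T)+C\rho^2$. So (4.3) holds for small $c_0$.

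### 4.4. Proof of (3.2)

Inequality (4.4) says that some posterior mass lies away from any given point. We now show that little mass can then lie very close to the mean. We continue in the setting of Section 4.2.

For $h>0$ let $\phi(x)=x/(|x|+h)$ on $\mathbb R^N$. Its Jacobian is symmetric, with all eigenvalues at least $h/(|x|+h)^2$. Put $\Phi(y)=\int\phi(\hat\psi-\psi)\,d\mu_y$, so that $|\Phi|\le1$. Differentiating both $\hat\psi$ and $\mu_y$, and using (4.5), we find
$$\sum_j\frac1{K_j}\frac{\partial\Phi_j}{\partial y_j}\ \ge\ \operatorname{var}_\mu\psi\int\frac{h}{(|\psi-\hat\psi|+h)^2}\,d\mu-\int|\psi-\hat\psi|\,d\mu .$$
The expectation of the left side is $E_u\langle\Phi,y-u\rangle\le A\sqrt N$. The last integral is at most $2\sqrt N$. Hence, for every $u$,
$$E_u\big[\operatorname{var}_\mu\psi\cdot\mu(|\psi-\hat\psi|\le h)\big]\le4(A+2)h\sqrt N .\tag{4.7}$$

We have $\mathcal B_u\subset\mathcal A_u$, because $\eta\le10^{-4}$. On $\mathcal B_u$ the posterior mass of $B^c$ is at most $\eta$. The mean of $\mu$ is within $3\rho$ of $\theta(u)$, so it differs from $\hat\theta$ by at most $3\eta\rho+\eta\rho$. If the event in (3.2) also occurs, then
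$$\mu\big(|\psi-\hat\psi|\le5\eta\sqrt N\big)\ge\tfrac12-\eta\ge\tfrac13 .$$
If moreover $T>\delta$, then $\operatorname{var}_\mu\psi\ge c_0N\delta/(8K)$ by Lemma 8.1(b). By (4.7) with $h=5\eta\sqrt N$, these three events occur together with probability at most $CK\eta/\delta$.

Choose $\delta=\sqrt\eta$ and use (4.4). Since $1\wedge K\sqrt\eta\le(K\sqrt\eta)^{1/K}\le2\eta^{1/(2K)}$, this proves (3.2). ∎

## 5. Proofs of Theorems 3.1 and 3.2

Put $\rho=100\varepsilon_n$ and let $n$ be large. We first show that $Q$, apart from a part of mass at most $e^{-cN}$, is a mixture of uniform distributions on cubes of size $\rho$. These cubes have a common dimension $N\ge n^c$, a fixed constant $A$, and $K=CK_n$.

*Sequence model.* Let the density of $\xi_1$ be at least $c_1$ on an interval of half-length $a_1$. For an integer $m$ put
$$\tau_m=a_1(2m)^{-1/2-\beta},\qquad \pi_1=c_1a_12^{-1/2-\beta}.$$
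For $m<i\le2m$ and $\tau\in[\tau_m/2,\tau_m]$, the law of $\theta_i$ dominates $\pi_1$ times the uniform law on an interval of half-length $\tau$. We can therefore generate $\theta_i$ by a coin toss that selects this uniform law with probability $\pi_1$.

Let $N=\lfloor\pi_1m/2\rfloor$. The ratio $\rho/(\sqrt N\tau_m)$ is asymptotic to a constant times $\rho m^\beta$. Hence there is $m\asymp\rho^{-1/\beta}$ for which $\tau=\rho/\sqrt N$ lies in $[\tau_m/2,\tau_m]$. Except with probability $e^{-cN}$, at least $N$ coins select the uniform law. Let $J$ consist of the first $N$ such indices. Given the coins and the coordinates outside $J$, the parameter is uniform on a cube, with $K_j\asymp n\rho^2m^{-1-2p}\asymp K_n$.

*Sampling models.* Condition on all coefficients in (2.3) outside level $l$. With $N=2^{lD}$ and $\tau=2^{-l\beta}$, this leaves
$$f_u=f^\circ+\tau\sum_{j=1}^Nu_j\varphi_j,\qquad u\sim\lambda,\tag{5.1}$$
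where the $\varphi_j$ are translates of $\varphi(2^l\cdot)$ supported on disjoint cells. In the three models, $s_j$ equals $\tau\varphi_j(z)$ times
$$1/f_u(z),\qquad \frac{y-f_u(z)}{f_u(z)(1-f_u(z))},\qquad y-f_u(z),$$
respectively. Hence $\int|s_j|^kq_u\lesssim\tau^k/N$ for $k=2,4$. Also $d(f_u,f_v)\ge c_2\tau|u-v|/\sqrt N$, since $d$ is equivalent to the $L^2$-distance on the functions (2.3). Choosing $l$ with $2^{-\beta}c_2\tau\le\rho\le c_2\tau$ gives a cube with $n\rho^2/N\asymp K_n$.

*Proof of Theorem 3.2.* Let $\Theta_n$ be the set of $\theta_0$ for which (3.1) holds, with $\gamma=\gamma_n$ and with $\theta_0$ in place of $\theta(u)$. By Theorem 3.4 and the mixture representation, these sets are typical. We have $\zeta\to0$ by (2.5). By (2.4), the probability of inaccuracy tends to zero uniformly on $\Theta_0$.

On the accuracy event the credible ball meets the ball of radius $\varepsilon_n$ around $\theta_0$, so $d(\hat\theta_n,\theta_0)\le\hat r_n+\varepsilon_n$. Therefore
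$$\theta_0\notin\hat C_n(\gamma,L)\quad\Longrightarrow\quad\hat r_n<\varepsilon_n/(L-1).\tag{5.2}$$
For $L\ge C\sqrt{K_n}$ the right side implies the event in (3.1). The argument is unchanged for a larger metric, whose balls are contained in $d$-balls of the same radius. ∎

*Proof of Theorem 3.1.* By increasing $C$ we may assume that $L\ge101$. Put $\eta=1/(100(L-1))$ and define $\Theta_n$ through (3.2) instead of (3.1). Condition (2.6) makes the probability of $\mathcal B_u^c$ tend to zero uniformly on $\Theta_0$. The right side of (5.2) implies the event in (3.2), which gives the first assertion. For the second, apply the first to all integers $M$ and $L$, and use the Borel–Cantelli lemma. ∎

## 6. Proof of Theorem 3.3

We repeat the argument of Section 4 separately at each point. Fix a small $\eta>0$ and consider the family (5.1), with $l$ chosen so that $\varepsilon_n\le\eta^2\tau\le2^\beta\varepsilon_n$. Then $n\tau^2/N\le K$ for a constant $K\ge1$ depending on $\eta$ and $M$. Constants implied by $\lesssim$ do not depend on $\eta$.

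Let $\mathcal Z_j$ be the cell supporting $\varphi_j$, and write $j=j(z)$ for $z\in\mathcal Z_j$. Let $d_j^2$ be the part of the integral defining $d^2$ that comes from $z\in\mathcal Z_j$. Put
$$B_j=\{f:d_j(f,f^\circ)\le C\tau/\sqrt N\},$$
with $C$ so large that $B_j\supset\{f:d_j(f,f_u)\le\tau/\sqrt N\}$ for every $u$. Let $\mu^j$ be the posterior conditioned on $B_j$.

Let $\chi_z(f)$ be $(f(z)-f^\circ(z))/(\tau\varphi_j(z))$, truncated to $[-1,1]$. Let $\hat\chi_z=\mu^j\chi_z$, and let $T_z$ be the dispersion of $\mu^j$ for $V=\chi_z$. We use the earlier convention if $\mu^j$ is undefined. Put $H_z=g(T_z)(u_j-\hat\chi_z)$.

*The score bound.* Apply (4.6) and Lemma 8.2 to $H_z$. Only observations in $\mathcal Z_j$ contribute, and the integral of $a^2q_u$ over these is $\lesssim\tau^2/N$. Also $b\le a$, and by Lemma 8.1(b) the variance of $\chi_z$ is at most $2r^2+2t_1$ when $g$ is positive. The inequalities used in Section 4.3 now give
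$$|E_u[H_zS_j]|\lesssim K\big(\omega+\sqrt{r^2+t_1}+\sqrt\tau\big).$$
Choose the constants $\omega,r,t_1\le1$ so that $|E_u[H_zS_j]|\le\eta$ for large $n$. Next choose $\delta\le1$ with $(\delta/t_1)^\omega\le1/4$, so that $g(\delta)\ge1/4$. Set $\gamma=\delta/4$ and $L=1+2/r$.

The field $R_j(u)=N\int_{\mathcal Z_j}E_uH_z\,dz$ satisfies $|R|\le2\sqrt N$ and $\sum_j\partial_j(w_jR_j)\ge NF$, where
$$F(u)=\int E_u\big[w_{j(z)}g(T_z)-2|u_{j(z)}-\hat\chi_z|\big]\,dz-\eta .$$
This function is Lipschitz with constant $C\sqrt K$. By Lemma 8.3,
$$F(u)\le2\eta\tag{6.1}$$
outside a set of measure $\exp(1-c\eta^2\sqrt{N/K})$.

*Accuracy at most points.* Put
$$\pi(z)=\Pi_n\big(f\notin B_{j(z)}\text{ or }|f(z)-f_u(z)|>\eta\tau\mid X\big),\qquad m_n=E_u\Pi_n\big(d(f,f_u)>\varepsilon_n\mid X\big).$$
In all three models $d(f,f_u)^2\gtrsim\int(|f-f_u|\wedge1)^2$, and $d^2=\sum_jd_j^2$. If $d(f,f_u)\le\eta^2\tau$, Markov's inequality shows that the condition in $\pi(z)$ holds only on a set of $z$ of measure $\lesssim\eta^2$. Hence
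$$\int E_u\pi(z)\,dz\lesssim\eta^2+m_n .\tag{6.2}$$
Furthermore, $|u_j-\hat\chi_z|\le2\big(1\wedge\eta/|\varphi_j(z)|\big)+2\pi(z)$.

Let $\Omega=\eta+\int_{[0,1]^D}(1\wedge\eta/|\varphi|)$, which tends to zero with $\eta$. From (6.1) and (6.2),
$$\int w_{j(z)}P_u(T_z\le\delta)\,dz\lesssim\Omega+m_n .$$
By Hoeffding's inequality, for $u$ outside a set of measure $e^{-2N\Omega}$, at most a fraction $2\sqrt\Omega$ of the $w_j$ are smaller than $\sqrt\Omega$. For such $u$,
$$\int P_u(T_z\le\delta)\,dz\lesssim\sqrt\Omega+m_n/\sqrt\Omega .\tag{6.3}$$
Let $\Theta_n$ consist of the $f_u$ with $u$ outside the two exceptional sets, for all $f^\circ$. These sets are typical.

*Coverage.* Suppose that $T_z>\delta$, $\pi(z)<1/2$ and $|\varphi_j(z)|\ge\eta$. The event $f(z)\in I_n(z)$ has $\mu^j$-probability at least $1-2\gamma$. If $I_n(z)$ had length at most $r\eta\tau$, Lemma 8.1(a) would give $T_z\le4\gamma=\delta$. So its length exceeds $r\eta\tau$. The interval also contains a point within $\eta\tau$ of $f_u(z)$, because $\pi(z)<1/2$. Hence $f_u(z)\in I_n(z,L)$.

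The set where $|\varphi_{j(z)}(z)|<\eta$ has measure at most $\Omega$. By (6.2) and (6.3), the integrated probability of noncoverage is $\lesssim\sqrt\Omega+m_n/\sqrt\Omega$. Under (2.4) we have $m_n\to0$ uniformly on $\Theta_0$, so it suffices to choose $\eta$ small. ∎

## 7. Proof of Proposition 3.5

The construction is a version of the frozen phase of Derrida's (1981) random energy model. We use the coordinates $\psi$ and $y$ of Section 4. Put $a=1/400$, $K_0=64/a^2$ and $m=Ka^2/4\ge2$. Then $|y-u|\le a\sqrt N/4$ with probability tending to one.

Take a Poisson process on $\mathbb R^N$ with one expected point per ball of radius $a\sqrt N$. Let the prior be uniform on its points of norm at most $2\sqrt N$, or a point mass at zero if there are none. The coordinates outside $J$ are fixed at those of $\theta(0)$.

The ordered distances from $y$ to the points of the whole process are $d_k=a\sqrt N\,\Gamma_k^{1/N}$, where the $\Gamma_k$ are the arrival times of a unit rate Poisson process. With probability tending to one,
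$$a\sqrt N/2\le d_1\le2a\sqrt N .$$
The nearest point then belongs to the support of the prior, and lies at distance at least $a\sqrt N/4$ from $u$. Since $x^{2/N}-1\ge(2/N)\log x$, the posterior odds of the $k$th point against the first are at most
$$\exp\big(-K(d_k^2-d_1^2)/2\big)\le(\Gamma_1/\Gamma_k)^m .$$

The points with $d_k>3a\sqrt N$ have total odds at most $\Gamma_1^2\sum_k\Gamma_k^{-2}1\{\Gamma_k>3^N\}$, which tends to zero in probability. All other points are within $\sqrt N/100$ of $u$. This gives assertion 1.

The total odds against the first point are at most $(\Gamma_1W)^m$, where $W^2=\sum_{k\ge2}(\Gamma_k-\Gamma_1)^{-2}$. The variable $W$ is finite, independent of $\Gamma_1$, and has a fixed law. Hence $P(\Gamma_1W\le\delta^{1/m})\ge c\delta^{1/m}$, which gives assertion 2.

So far the probabilities include the choice of the Poisson process. By Markov's inequality we can discard a set of realizations of probability $o(1)$ so that assertion 1 holds uniformly over the remaining ones. At least one of these also satisfies assertion 2. ∎

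## 8. Technical lemmas

**Lemma 8.1.** *The dispersion $T$ is Lipschitz in total variation and has the following properties.*

*(a) If $V$ lies in a set of diameter at most $r$ with $\mu$-probability at least $1-\gamma$, then $T(\mu)\le2\gamma$.*

*(b) If $V$ lies $\mu$-almost surely in a set of diameter $\Delta$, then*
$$r^2T(\mu)/8\le\operatorname{var}_\mu V\le2r^2+\Delta^2T(\mu)/2 .$$

*(c) There is a probability measure $\nu\ll\mu$ such that, for every probability density $\varrho$ relative to $\mu$,*
$$|T(\varrho\mu)-T(\mu)|\le3T(\mu)\int|\varrho-1|\,d\nu .$$

*Proof.* Part (a) holds because $k(V_1,V_2)=0$ when both variables lie in the set.

For the first inequality in (b), note that $k(V_1,V_2)>0$ forces one of the variables to be farther than $r/2$ from $\mu V$, and use Chebyshev's inequality. For the second, take $V_1,V_2$ independent and use $|V_1-V_2|^2\le4r^2+\Delta^2k(V_1,V_2)$.

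For (c), assume first that $V$ is the identity. For a bounded Lipschitz cost on a Polish space, Kantorovich duality holds and both problems have solutions [Villani (2009), Theorem 5.10]. Thus $T(\mu)$ is the minimum of $\mu m_1+\mu m_2$ over functions with $m_1(v)+m_2(v')\ge k(v,v')$. The kernel $k$ is symmetric, vanishes on the diagonal and is bounded by one. Passing to $m=(m_1+m_2)\wedge2$ therefore gives
$$T(\mu)=\min\{\mu m:\ 0\le m\le2,\ \ m(v)+m(v')\ge2k(v,v')\}.$$
This shows the Lipschitz property. With $m$ optimal for $\mu$, it also gives
$$T(\varrho\mu)\le T(\mu)+\int|\varrho-1|\,m\,d\mu .$$

Conversely, let $\pi$ be an optimal coupling for $\mu$. Both marginals of $\pi'=(\varrho(v)\wedge\varrho(v'))\pi$ are at most $\varrho\mu$. Every admissible $m'$ thus satisfies $\int m'\varrho\,d\mu\ge\int k\,d\pi'$, whence
$$T(\varrho\mu)\ge T(\mu)-\int\big(|\varrho(v)-1|+|\varrho(v')-1|\big)k\,d\pi .$$
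The measure $m\mu$ and the two marginals of $k\pi$ each have mass $T(\mu)$. Let $\nu$ be their normalized sum, or $\nu=\mu$ if $T(\mu)=0$.

For general $V$, apply this to the law $\mu_0$ of $V$ and the density $E_\mu(\varrho\mid V)$, obtaining a measure $\nu_0$. Define $\nu$ by $d\nu/d\mu=(d\nu_0/d\mu_0)(V)$ and use Jensen's inequality. ∎

The next lemma bounds the effect of one observation. It requires no bounds on likelihood ratios.

**Lemma 8.2.** *Let $q$ be a positive density, let $\mu_x(d\theta)\propto q_\theta(x)\mu(d\theta)$, and let $\nu$ be as in Lemma 8.1(c). Put*
$$a(x)^2=\int\big(\sqrt{q_\theta(x)/q(x)}-1\big)^2d(\mu+\nu)(\theta),\qquad b(x)^2=\operatorname{var}_\mu\sqrt{q_\theta(x)/q(x)} .$$
*For a measurable $\chi$ with $|\chi|\le1$ and a number $|v|\le1$, let $H(\mu)=g(T(\mu))(v-\mu\chi)$. Then, for a universal constant $C$,*
$$|H(\mu_x)-H(\mu)|\le C\big(\omega a\,G(T(\mu))+b\,g(T(\mu))\operatorname{sd}_\mu\chi+a^2\wedge1\big),$$
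$$G(T(\mu))\le2G(T(\mu_x))+C(a^2\wedge1).$$

*Proof.* Both inequalities are trivial if $a>1/100$, which includes the case that $\mu_x$ is undefined. So let $a\le1/100$.

The integral of $|q_\theta(x)/q(x)-1|$ under either $\mu$ or $\nu$ is at most $2a+a^2\le3a$. Hence $\bar q=\int q_\theta(x)\,d\mu$ satisfies $|\bar q/q(x)-1|\le3a$, and $\varrho=q_\theta(x)/\bar q$ satisfies $\int|\varrho-1|\,d\nu\le7a$. By Lemma 8.1(c), the ratio $(\delta+T(\mu_x))/(\delta+T(\mu))$ is within $21a\le0.21$ of one. Therefore
$$|G(T(\mu_x))-G(T(\mu))|\le34\,\omega a\,G(T(\mu)).\tag{8.1}$$
This gives the second inequality.

Write $\sqrt{q_\theta(x)/q(x)}=m+Y$ with $\mu Y=0$. Then $0\le m\le1.01$ and $\mu Y^2=b^2\le a^2$, and
$$|\mu_x\chi-\mu\chi|=\frac{q(x)}{\bar q}\,\big|\operatorname{cov}_\mu(\chi,2mY+Y^2)\big|\le3b\operatorname{sd}_\mu\chi+3a^2 .$$
Finally,
$$H(\mu_x)-H(\mu)=\big(g(T(\mu_x))-g(T(\mu))\big)(v-\mu_x\chi)-g(T(\mu))(\mu_x\chi-\mu\chi).$$
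Together with (4.1) and (8.1), the last two displays give the first inequality. ∎

The divergence theorem yields an inequality on average over the cube. An exponential tilt turns it into an inequality at nearly all points.

**Lemma 8.3.** *Let $R:U\to\mathbb R^N$ be Lipschitz with $|R|\le3\sqrt N$, and let $F:U\to\mathbb R$ be Lipschitz with constant $\Lambda$. If $\sum_j\partial_j(w_jR_j)\ge NF$ almost everywhere, then for every $\sigma>0$,*
$$\lambda(F>2\sigma)\le\exp\big(1-\sigma^2\sqrt N/(3\Lambda)\big).$$

*Proof.* Put $t=\sigma\sqrt N/(3\Lambda)$. Since $w_j$ vanishes on the faces $u_j=\pm1$,
$$0=\int\sum_j\partial_j\big(e^{t(F-\sigma)}w_jR_j\big)\,d\lambda\ \ge\ \int e^{t(F-\sigma)}\big(NF-3t\Lambda\sqrt N\big)\,d\lambda=N\int e^{t(F-\sigma)}(F-\sigma)\,d\lambda .$$
As $xe^{tx}\ge-1/(et)$ for all $x$, we get $\sigma e^{t\sigma}\lambda(F>2\sigma)\le1/(et)$. This proves the claim if $t\sigma\ge1$. Otherwise the claim is trivial. ∎

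## 9. Concluding remarks

The results identify the order of magnitude of posterior uncertainty. They do not calibrate it: the constants are large and depend on $Q$ and on the constant in the contraction rate. The exceptional truths are shown to be few, but are not described. For a specific prior, an explicit condition such as the polished tail condition therefore gives additional information.

We proved coverage at every fixed credible level only in the sequence model. In the sampling models the level must be sufficiently high. If the rate loses a logarithmic factor, the level must tend to one, and Proposition 3.5 shows that the underlying inequality cannot avoid this without further information on the prior. Empirical Bayes and variational posteriors are not covered, since the proofs use Bayes' formula for a prior that does not depend on the data.

Theorem 3.2 applies to supremum-norm balls in regression, but there the optimal rate corresponds to $K_n\asymp\log n$. Whether optimal contraction in that norm implies coverage of simultaneous bands, with a fixed level and a fixed blow-up factor, remains open.
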